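\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\pn}{\mathbb P_n}
\newcommand{\en}{\mathbb E_n}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title{\bf Local convergence of large random triangulations coupled with a Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that large random planar triangulations weighted by a ferromagnetic Potts model converge for the local topology, for every number of colours, every temperature and every external field. The same holds for the random-cluster model with arbitrary parameters, and for the antiferromagnetic Ising model in an arbitrary field. The case of the Ising model without field is a theorem of Albenque, Ménard and Schaeffer, which rests on an exact solution. Here no partition function is computed. We also show that all these limits are recurrent, as those authors conjectured for the Ising model.
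\end{abstract}

\section{Introduction}

Angel and Schramm \cite{AS} showed in 2003 that uniform triangulations of the sphere have a limit for the local topology of Benjamini and Schramm \cite{BS}. This limit, the Uniform Infinite Planar Triangulation, has become the basic example of a random planar lattice. Its recurrence was established ten years later by Gurel-Gurevich and Nachmias \cite{GGN}.

Other geometries appear when each triangulation is weighted by the partition function of a model of statistical physics, the classical example being the Ising model \cite{BK}. Starting from the enumeration of Bernardi and Bousquet-Mélou \cite{BBM1}, Albenque, Ménard and Schaeffer \cite{AMS} proved that Ising-weighted triangulations without external field converge locally at every temperature. They called the limit the Infinite Ising Planar Triangulation (IIPT). Their proof uses the symmetry between the two spins and, above all, the algebraicity of the generating series. For the Potts model with a general number of colours, the generating series is only known through nonlinear differential equations \cite{BBM2}, and this route is not available.

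\subsubsection*{Main results}

The purpose of this paper is to prove local convergence without solving the model. We treat spin models and random-cluster models together. Fix a finite set $S$ of spins, weights $h_a>0$ for $a\in S$, a symmetric function $J:S^2\to[0,\infty)$ and a real number $q>0$. A \emph{decoration} of a map gives a spin $\sigma(x)\in S$ to each vertex $x$, and declares each edge \emph{open} or \emph{closed}. The \emph{clusters} are the connected components of the graph formed by all the vertices and the open edges. A decorated map $T$ with $k(T)$ clusters has weight
\begin{equation}\label{eq:weight}
w(T)=q^{k(T)}\prod_{x\in V(T)}h_{\sigma(x)}\prod_{xy\text{ open}}J\big(\sigma(x),\sigma(y)\big).
\end{equation}
For $n\geq3$, let $Z_n$ be the total weight of the rooted decorated triangulations of the sphere with $n$ vertices, loops and multiple edges being allowed. Let $\pn=w/Z_n$ be the corresponding probability measure.

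The ball $B_R(T)$ consists of the faces that have a vertex at distance less than $R$ from the root vertex, with their decoration. A sequence converges for the \emph{local topology} if each of its balls is eventually constant. An infinite triangulation is \emph{one-ended} if the complement of each ball has exactly one infinite component.

\begin{theo}\label{th:main}
Let $q>0$, $v>0$ and the weights $h_a>0$ be arbitrary. Assume one of the following:
\begin{itemize}
\item[\rm(F)] $S$ is any finite set and $J(a,b)=v\one_{a=b}$;
\item[\rm(AF)] $S$ has two elements and $J(a,b)=v\one_{a\neq b}$.
\end{itemize}
Then $\pn$ has a weak limit for the local topology as $n\to\infty$. This limit is carried by one-ended infinite decorated triangulations.
\end{theo}

The Potts model with coupling $\nu>0$ and external field $(\log h_a)_{a\in S}$ gives a triangulation with spins the weight $\nu^m\prod_xh_{\sigma(x)}$, where $m$ is the number of monochromatic edges. Take $q=1$ and sum over the states of the edges, using one of the identities
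\[
\nu^{\one_{a=b}}=1+(\nu-1)\one_{a=b}=\nu\big(1+(\nu^{-1}-1)\one_{a\neq b}\big).
\]
Then (F) gives the Potts model with $\nu>1$, and (AF) gives the Ising model with $\nu<1$. When $|S|=1$, (F) is the random-cluster model with edge parameter $v/(1+v)$. If in addition $q=1$, the underlying triangulation is uniform, which takes care of $\nu=1$. We obtain the following statement.

\begin{coro}\label{co:models}
Large random triangulations converge in law for the local topology when coupled with:
\begin{enumerate}
\item the Ising model, for every $\nu>0$ and every external field;
\item the Potts model with any number of colours, for every $\nu\geq1$ and every external field;
\item the random-cluster model, for every real $q>0$ and every edge parameter in $(0,1)$.
\end{enumerate}
\end{coro}

The main theorem of \cite{AMS} is the zero-field case of the first item. That paper also proves that the critical IIPT is recurrent. The proof needs a numerical estimate, which was observed to hold for $\nu$ between $0.3$ and $2$, and recurrence is conjectured there for every $\nu$. Our second result proves the conjecture and does not require (F) or (AF).

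\begin{theo}\label{th:rec}
For every choice of $S$, $h$, $J$ and $q$, the sequence $(\pn)$ is tight. Each of its subsequential limits is almost surely one-ended and recurrent for the simple random walk. In particular, the IIPT is recurrent for every $\nu>0$.
\end{theo}

Every positive nearest-neighbour interaction is proportional to some $1+J$, so Theorem~\ref{th:rec} applies to all of them. This includes the antiferromagnetic Potts model with three or more colours, for which we do not prove that the subsequential limit is unique. Unlike the method of \cite{AMS}, ours gives no explicit critical point or exponent.

\subsubsection*{Connection with other works}

Apart from \cite{AMS}, the closest results are those of Sheffield \cite{She} and Chen \cite{Chen}. They construct the local limit of general planar maps with a random-cluster model, and Chen proves its recurrence. These works allow every $q$, but they rely on a bijection that is effective at the self-dual point, for a self-dual class of maps. Chen and Turunen \cite{CT} obtain local limits of Ising triangulations with a long boundary, and Albenque and Ménard \cite{AM} study the clusters of the IIPT, both in zero field. With a field, Tokka \cite{Tok1} derives asymptotics for the Ising partition function of tetravalent maps. Local limits of Ising maps appear as a perspective in his work on regular bipartite maps \cite{Tok2}. The three-state Potts model on triangulations was solved by Bousquet-Mélou and Notarantonio \cite{BMN}. We know of no earlier local limit theorem for interacting spins on triangulations with a field, or with three or more colours.

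Several of our tools are borrowed. Cutting a map along its clusters is the gasket decomposition of Borot, Bouttier and Guitter \cite{BBG}. The random walk attached to a peeling exploration, the universality of its descending ladder heights, and the way it ricochets when a loop is crossed are due to Budd \cite{Budd1,Budd2}; see also \cite{Kam,Kor}. The infinite-volume limit of the loop model is discussed in \cite[Section~6.3]{Budd2}, where its existence is assumed. The idea of identifying subsequential limits from rough combinatorial estimates comes from Budzinski and Louf \cite{BL} and Budzinski \cite{Bud}. Our ratio limit lemma adapts an argument of Kesten \cite{Kes}, and our bound on degrees adapts the double counting of McDiarmid and Reed \cite{MR}.

\section{Enumerative results}

\subsection{Decorated triangulations: definitions and generating series}

All maps are planar and rooted at an oriented edge. The \emph{root face} lies on the right of this edge, and its degree is the \emph{perimeter}. The other faces are called \emph{inner}, as are the vertices not incident to the root face. Decorations of weight zero are discarded. We write $A[n]$ for the coefficient of $t^n$ in a series $A$. The notation $f\lesssim g$ means $f\leq Cg$ for a constant $C$, and $f\asymp g$ means $f\lesssim g\lesssim f$.

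In this section we assume (F) or (AF), except in statements that concern only $Z_n$. Under (F), set $d=1$ and $\bar a=a$. Under (AF), set $d=2$ and let $\bar a$ be the spin other than $a$. We take $S=\{1,\dots,|S|\}$, with $h_1=\max_ah_a$. We need two families of maps with triangular inner faces.

A \emph{wired piece} is such a map, with a boundary that need not be simple, and with a decoration in which all boundary edges are open. Its size is its number of vertices. Its weight is \eqref{eq:weight} without the factor $q$ of the boundary cluster. Let $F^a_p(t)$ be the generating series by size of wired pieces of perimeter $p$ whose root vertex has spin $a$. In particular $F_0^a=th_a$ counts the map with no edge.

A \emph{free piece} is such a map with a simple boundary, in which only the inner vertices carry spins and every edge touching the boundary is closed. Its size is its number of inner vertices. Its weight is \eqref{eq:weight}, computed on the graph induced by the inner vertices. Let $X_p(t)$ be the generating series of free pieces of perimeter $p\geq1$. As usual, the map reduced to one edge counts as a piece of perimeter $2$, with size $0$ and weight $1$. We set $X_p=0$ for $p\leq0$, and
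\[
\widetilde X_p=X_p-\one_{p=2},\qquad M_p=q\sum_{a\in S}F_p^a.
\]

Under (AF), clusters are bipartite, so $F^a_p=0$ for odd $p$. Moving the root one step along the boundary gives $F_p^a=F_p^{\bar a}$ for $p\geq1$. Under (F), we can recolour the boundary cluster with the spin $1$. In both cases,
\begin{equation}\label{eq:dom}
F^a_p[n]\leq F^1_p[n].
\end{equation}
We call $X_p$ and $F^a_{dp}$, for $p\geq1$ and $a\in S$, the \emph{basic series}.

\begin{prop}\label{prop:tutte}
The basic series satisfy
\begin{align}
X_p&=\one_{p=2}+\sum_{i+j=p+1}X_iX_j+\sum_{j\geq0}M_jX_{p+j+1}, &&p=1,2,\dots,\label{eq:X}\\
F^a_p&=v\sum_{\substack{i+j=p-2\\ i,j\geq0}}F^a_iF^{\bar a}_j+v\sum_{k\geq1}\widetilde X_kF^a_{p+k-2}, &&p=d,2d,\dots\label{eq:F}
\end{align}
\end{prop}

\begin{proof}
Take a free piece other than the single edge, and remove the triangle adjacent to the root edge. If its third corner is on the boundary, two free pieces remain. Otherwise this corner belongs to a cluster $C$, and the boundary lies in one face of $C$, of degree $j\geq0$. Together with the contents of its other faces, $C$ is a wired piece of perimeter $j$, which we root at the corner containing the triangle. What is left is an open disc whose contour has length $(p-1)+2+j$. Every edge inside this disc that touches the contour is closed, so the disc contains a free piece. Conversely, any two pieces with these perimeters can be glued in this way. This proves \eqref{eq:X}.

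In the same way, a wired piece consists of its boundary cluster and of a free piece, other than the single edge, in each inner face of that cluster. Delete the root edge. If it has the root face on both sides, two wired pieces remain. Otherwise it borders an inner face of the cluster, of some degree $k$. We are then left with the content of that face and a wired piece of perimeter $p+k-2$. This proves \eqref{eq:F}.
\end{proof}

\subsection{Main enumerative result}

After expanding $M_j$, each of the equations \eqref{eq:X} and \eqref{eq:F} takes the form
\begin{equation}\label{eq:abstract}
A=\text{constant}+\sum_ic_iA_i'A_i'',\qquad c_i\in\{1,q,v\}.
\end{equation}

\begin{theo}\label{th:enum}
There is $\rho\in(0,\infty)$ such that every basic series $A$ satisfies $A(\rho)<\infty$,
\[
\frac{A[n]}{A[n+1]}\longrightarrow\rho\qquad\text{and}\qquad\frac{A[n]}{X_1[n]}\longrightarrow\kappa(A)\in(0,\infty).
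\]
Moreover, with $\kappa(\widetilde X_p)=\kappa(X_p)$ and $\kappa=0$ on polynomials, each equation \eqref{eq:abstract} gives
\begin{equation}\label{eq:linear}
\kappa(A)=\sum_ic_i\big(A_i'(\rho)\kappa(A_i'')+\kappa(A_i')A_i''(\rho)\big).
\end{equation}
\end{theo}

\noindent\textbf{Main steps of the proof of Theorem~\ref{th:enum}.}
In Section~\ref{sub:surgery}, surgery on maps gives the first limit and shows that the ratios $A[n]/X_1[n]$ are bounded above and below. In Section~\ref{sub:walks}, we show that their subsequential limits solve linear equations associated with random walks. These walks define a number $\theta\leq1$, which measures the exponential cost of a long cluster boundary. If $\theta=1$, a Harnack inequality shows that the solution is unique (Section~\ref{sub:harnack}). If $\theta<1$, the basic series lie on an analytic curve and singularity analysis applies (Section~\ref{sub:analytic}). We never need to know which case occurs.

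\subsection{Estimates by surgery}\label{sub:surgery}

The statements about $Z_n$ in this subsection hold for every $J$.

We start with an operation that we call \emph{grafting}. Let $T$ be a decorated map with a marked corner in a triangular face, and let $T'$ be a decorated triangulation of the sphere. Draw a loop in the marked corner, and draw $T'$ inside the loop with its root face turned outwards. Restore triangular faces by adding one edge outside the loop and four inside, according to a fixed rule. The six new edges are closed, so sizes add and weights multiply.

Suppose that $T$ is a triangulation of the sphere marked at its root corner, and root the result on the loop. The six edges can be located from the root and removed, so the operation is injective. Hence
\begin{equation}\label{eq:graft}
\sum_mZ_mZ_{n-m}\leq Z_n .
\end{equation}

\begin{lemm}\label{lem:ratio}
There is $\rho\in(0,\infty)$ such that $Z_n/Z_{n+1}\to\rho$ and $\sum_nZ_n\rho^n<\infty$. Every basic series $A$ satisfies $A[n]/A[n+1]\to\rho$, and $A[n]\asymp Z_n$ for large $n$, with constants depending on $A$.
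\end{lemm}

\begin{proof}
The number of triangulations grows at most exponentially. By \eqref{eq:graft} and Fekete's lemma, $Z_n=\rho^{-n+o(n)}$ for some $\rho\in(0,\infty)$. Grafting into a fixed piece gives $A[n]\gtrsim Z_{n-n_0}$ for some $n_0$. Conversely, put a new vertex in the root face of a piece, join it to all corners by closed edges, and give the spin $1$ to the vertices that have none. This gives $A[n]\lesssim Z_{n+n_1}$ for some $n_1$. Therefore
\begin{equation}\label{eq:root}
A[n]=\rho^{-n+o(n)}.
\end{equation}

Now let $A$ be a basic series or the series $\sum_nZ_nt^n$. Call an inner vertex \emph{removable} if it has degree $3$, carries no loop and has only closed edges. Let $N$ be the number of removable vertices in a map of size $n$ counted by $A$, and let $m_n$ be its weighted mean. Deleting a removable vertex is the inverse of inserting one in an inner face. So
\[
A[n+1]\,m_{n+1}=cf_nA[n],
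\]
where $c=q\sum_ah_a$ and $f_n=2n+\text{constant}$ is the number of inner faces.

A deletion decreases $N$ by at most $4$. The same bijection therefore shows that the mean of $N(N-4)$ in size $n+1$ is at most $cf_nA[n]m_n/A[n+1]=m_{n+1}m_n$. By Jensen's inequality, $m_{n+1}\leq m_n+4$. Thus $\rho_n=A[n]/A[n+1]=m_{n+1}/(cf_n)$ satisfies
\[
\rho_{n+1}\leq\rho_n+C/n .
\]
Given $\varepsilon>0$, there is then $\delta>0$ with the following property for large $n$. If $\rho_n\geq\rho+2\varepsilon$, then $\rho_k\geq\rho+\varepsilon$ for all $k\in[(1-\delta)n,n]$. If $\rho_n\leq\rho-2\varepsilon$, then $\rho_k\leq\rho-\varepsilon$ for all $k\in[n,(1+\delta)n]$. By \eqref{eq:root}, neither happens infinitely often, so $\rho_n\to\rho$.

The bounds of the first paragraph now give $A[n]\asymp Z_n$. Finally, divide \eqref{eq:graft} by $Z_n$ and apply Fatou's lemma to get $\sum_mZ_m\rho^m\leq1$.
\end{proof}

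The next lemma is usually deduced from precise asymptotics of $Z_n$.

\begin{lemm}\label{lem:conv}
We have $\displaystyle\lim_{N\to\infty}\limsup_{n\to\infty}\frac1{Z_n}\sum_{N\leq m\leq n-N}Z_mZ_{n-m}=0$.
\end{lemm}

\begin{proof}
Call a loop \emph{central} if it has at least $N$ faces on each side, and let $\Lambda$ be the number of central loops. Grafting two triangulations with at least $N\geq3$ vertices each produces a central loop. Since $\pn$ is invariant under uniform re-rooting, the quantity to be bounded is at most $\en[\Lambda]/(3n-6)$.

The loops of a triangulation cut its faces into regions, and the regions form a tree whose edges are the loops. The central loops form a subtree with at most $2n/N$ leaves. This subtree splits into at most $4n/N$ paths whose inner nodes have degree $2$ in it. Take for each path the faces lying between its first and last loops. These sets are disjoint, so they contain at most $2n$ faces in total. We can therefore split the central loops into at most $6n/N$ groups, with at most $N$ faces between any two loops of the same group. By the Cauchy--Schwarz inequality,
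\begin{equation}\label{eq:CS}
\Lambda^2\leq\frac{6n}N(\Lambda+\Pi),
\end{equation}
where $\Pi$ is the number of ordered pairs of distinct loops with at most $N$ faces between them.

Take such a pair whose first loop is the root edge. Cut along both loops, and fill each of the four holes with a new vertex attached by a closed edge. We get three triangulations with $n+6$ vertices in total. The middle one has $m\leq N+3$ vertices and carries a marked edge besides its root. This operation is boundedly many to one, and changes the weight by a bounded factor. Re-rooting invariance and \eqref{eq:graft} give
\[
\en[\Pi]\leq Cn\sum_{m\leq N+3}mZ_m\frac{Z_{n+6-m}}{Z_n},
\]
where $C$ does not depend on $N$. By \eqref{eq:CS} and Lemma~\ref{lem:ratio},
\[
\limsup_n\frac{\en[\Lambda]^2}{n^2}\leq\frac{C'}N\Big(1+\sum_{m\leq N+3}mZ_m\rho^m\Big).
\]
The right-hand side tends to $0$ as $N\to\infty$, because $\sum_mZ_m\rho^m<\infty$.
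\end{proof}

\subsection{Subsequential limits and random walks}\label{sub:walks}

Call a sequence of integers $n\to\infty$ \emph{good} if the following ratios converge along it: $A[n]/Z_n$ for every basic series $A$, and $Z_n^{-1}\sum_j(F^a_jX_{j+k})[n]$ for every $a\in S$ and $k\in\mathbb Z$. All these ratios are bounded. Indeed, \eqref{eq:X} gives the coefficientwise bound $q\sum_jF_j^aX_{j+k}\leq X_{k-1}$ for $k\geq2$. It also gives $X_p\leq X_2X_p\leq X_{p+1}$, which handles $k<2$. So every sequence has a good subsequence.

Fix a good sequence, and write $\dot A$ for the limit of $A[n]/Z_n$ along it. This is positive for basic series and zero for polynomials. By Lemmas~\ref{lem:ratio} and~\ref{lem:conv}, for two such series,
\begin{equation}\label{eq:product}
(A'A'')[n]/Z_n\longrightarrow A'(\rho)\dot A''+\dot A'A''(\rho).
\end{equation}
The sums in \eqref{eq:X} and \eqref{eq:F} are infinite, so some mass may escape in the limit. We record it in the \emph{defects}
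\[
E^a_k=\lim_{L\to\infty}\lim_n\frac1{Z_n}\sum_{j\geq L}(F^a_jX_{j+k})[n]\in[0,\infty).
\]
To prove Theorem~\ref{th:enum}, it remains to show that
\begin{equation}\label{eq:goal}
\text{the defects vanish, and the ratios $\dot A/\dot X_1$ do not depend on the good sequence.}
\end{equation}

For each \emph{type} $\tau\in\{0\}\cup S$, define step weights $\mu_\tau(s)$, $s\in\mathbb Z$, through $\hat\mu_\tau(z)=\sum_s\mu_\tau(s)z^{-s}$ and
\begin{equation}\label{eq:mu}
\begin{aligned}
\hat\mu_0(z)&=2\sum_{i\geq1}X_iz^{i-1}+\sum_{j\geq0}M_jz^{-j-1},\\
\hat\mu_a(z)&=vz^{2/d}\Big(t(h_a+h_{\bar a})+2\sum_{i\geq1}F^a_{di}z^i+\sum_{k\geq1}\widetilde X_{dk}z^{-k}\Big).
\end{aligned}
\end{equation}
These weights are series in $t$ with nonnegative coefficients, and they are nonconstant for every $s\leq1$. Unless $t$ is mentioned, they and the quantities built from them are evaluated at $t=\rho$. Set $u_\tau(0)=0$ and, for $p\geq1$,
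\[
\begin{aligned}
u_0(p)&=\dot X_p, & u_0(-p)&=\tfrac q2\textstyle\sum_a\dot F^a_p, & e_0(p)&=q\textstyle\sum_aE^a_{p+1},\\
u_a(p)&=\dot F^a_{dp},\qquad & u_a(-p)&=\tfrac12\dot X_{dp},\qquad\qquad & e_a(p)&=vE^a_{2-dp}.
\end{aligned}
\]
Divide the coefficients of $t^n$ in \eqref{eq:X} and \eqref{eq:F} by $Z_n$, and use \eqref{eq:product}. Both equations become
\begin{equation}\label{eq:harm}
u_\tau(p)=\sum_{s\in\mathbb Z}\mu_\tau(s)u_\tau(p+s)+e_\tau(p),\qquad p\geq1.
\end{equation}

The weight of a path in $\mathbb Z$ is the product of the weights $\mu_\tau$ of its steps. Let $H_\tau(p,j)$ be the total weight of the paths from $p$ to $-j$ that stay positive before their last step. Let $Q_\tau(p,p')=\mu_\tau(p'-p)$ for $p,p'\geq1$. Iterating \eqref{eq:harm} gives
\begin{equation}\label{eq:riesz}
u_\tau(p)=\sum_{j\geq1}H_\tau(p,j)u_\tau(-j)+\phi_\tau(p),\qquad
\phi_\tau=\sum_{m\geq0}Q_\tau^me_\tau+\lim_{m\to\infty}Q_\tau^mu_\tau\geq0,
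\end{equation}
where the last limit is nonincreasing.

Although $\mu_\tau$ is unknown, $H_\tau$ can be estimated. Fix $\tau$ and drop it from the notation. For $k\geq1$, let $\chi_k$ be the weight of the paths from $0$ to $-k$ that are nonnegative before their last step. For $k\geq0$, let $\eta_k$ be the weight of the nonempty paths from $0$ to $k$ whose intermediate values are negative. Set
\[
\chi(z)=\sum_{k\geq1}\chi_kz^k,\qquad\eta(z)=\sum_{k\geq0}\eta_kz^{-k},\qquad\frac1{1-\chi(z)}=\sum_{k\geq0}r_kz^k,
\]
and $r_k=\eta_k=0$ for $k<0$. The following lemma is a version of the universality found by Budd \cite{Budd1}.

\begin{lemm}\label{lem:ladder}
For $|t|\leq\rho$, the series $\chi_k$, $\eta_k$ and $r_k$ converge, $\Delta(z)=(1-\chi(z))^2$ is a polynomial of degree at most $2$, and
\begin{equation}\label{eq:WH}
\sum_s\mu(s)r_{k+s}+\one_{k=0}=r_k+\eta_{-k},\qquad k\in\mathbb Z.
\end{equation}
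At $t=\rho$, there is $\beta=\beta_\tau>0$ such that $\chi(1/\beta)=1$, $\sum_k\eta_k\beta^k\leq1$ and, uniformly in the indices,
\begin{equation}\label{eq:H}
\chi_k\asymp\frac{\beta^k}{k^{3/2}},\qquad r_k\asymp\frac{\beta^k}{\sqrt{k+1}},\qquad H(p,j)\asymp\frac{\beta^{p+j}\sqrt p}{(p+j)\sqrt j}\quad(p,j\geq1).
\end{equation}
\end{lemm}

\begin{proof}
We first work with formal series in an extra variable $g$, which counts inner faces and open edges, and we multiply $\hat\mu$ by $g$. Every coefficient in $g$ is then a Laurent polynomial in $z$. The Wiener--Hopf factorisation
\[
1-\hat\mu=(1-\chi)(1-\eta)
\]
holds formally: cut a path at its first minimum and reverse the order of the remaining steps. It gives \eqref{eq:WH}.

Next, $\hat\mu^2-2\hat\mu$ contains no power $z^k$ with $k\geq3$. For $\tau=0$, the vanishing of that coefficient is equation \eqref{eq:X} with $p=k+1$. For $\tau=a$, it is equation \eqref{eq:F} with $p=dk-2$, since $F_i^a=F_i^{\bar a}$ for $i\geq1$. In both equations, the sums now carry a factor $g$. As $(1-\eta)^{-1}$ has no positive power of $z$, the series $(1-\chi)^2=(1-\hat\mu)^2(1-\eta)^{-2}$ has no power $z^k$ with $k\geq3$. In other words, $2\chi_k=\sum_{i+j=k}\chi_i\chi_j$ for $k\geq3$. This identity and \eqref{eq:WH} relate series with nonnegative coefficients, so we may set $g=1$ in them.

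Take $t=\rho$. Cutting a path at its first minimum before the last step gives
\begin{equation}\label{eq:Hsum}
H(p,j)=\sum_{i=1}^pr_{p-i}\chi_{i+j}.
\end{equation}
By \eqref{eq:riesz}, $u(p)\geq r_{p-1}\chi_3u(-2)$. Here $u(-2)>0$ and $\chi_3\geq\mu(-3)>0$. So all the $r_k$ are finite, and so are the $\chi_k\leq r_k$.

Write $\Delta=(1-\alpha z)(1-\beta z)$ with $|\alpha|\leq|\beta|$. All the $\chi_k$ are positive, so $\Delta$ is not a square and $\alpha\neq\beta$. By Pringsheim's theorem we can take $\beta>0$. Since $\alpha+\beta=2\chi_1>0$, we get $|\alpha|<\beta$. The identity $\chi=1-\sqrt\Delta$ now gives $\chi(1/\beta)=1$ and the estimates for $\chi_k$ and $r_k$. By \eqref{eq:Hsum}, $\beta^{-p-j}H(p,j)$ is of order $\sum_{i\leq p}(p-i+1)^{-1/2}(i+j)^{-3/2}$. This sum is of order $p^{1/2}j^{-3/2}$ when $j\geq p$, and of order $(pj)^{-1/2}$ when $j\leq p$. This proves \eqref{eq:H}.

Finally, use the tilted step weights $\mu(s)\beta^s$. Since $\sum_k\chi_k\beta^{-k}=1$, the paths started at any $p\geq0$ and stopped on becoming negative have total tilted weight $1$. Decomposing at the first step gives $\sum_s\mu(s)\beta^s=1$. The numbers $\eta_k\beta^k$ are thus probabilities of disjoint events, and their sum is at most~$1$.
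\end{proof}

By \eqref{eq:dom} we have $\mu_a\leq\mu_1$, and hence $H_a\leq H_1$ and $\beta_a\leq\beta_1$. Set
\[
\theta=\beta_0^d\,\beta_1 .
\]
This number does not depend on the good sequence. Keeping only the term $j=2$ in \eqref{eq:riesz} gives
\begin{equation}\label{eq:lower}
u_\tau(p)\gtrsim\beta_\tau^p\,p^{-1/2}.
\end{equation}
Therefore $u_1(1)\geq\frac12\sum_jH_1(1,j)u_0(dj)\gtrsim\sum_j\theta^jj^{-2}$, and $\theta\leq1$.

\subsection{The case \texorpdfstring{$\theta=1$}{theta=1}: a Harnack inequality}\label{sub:harnack}

\begin{lemm}\label{lem:logconvex}
For every $k\in\mathbb Z$, we have $(E_k^1)^2\leq E^1_{k-1}E^1_{k+1}$.
\end{lemm}

\begin{proof}
Let $p\geq4$. Sample a free piece of perimeter $p+1$ and size $n$ proportionally to its weight, and let $N$ be its number of boundary vertices of degree $2$. Removing such a vertex leaves an arbitrary free piece of perimeter $p$, with the same size and weight. Two such vertices cannot be adjacent. Hence
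\[
\mathbb E[N]=(p+1)\frac{X_p[n]}{X_{p+1}[n]},\qquad\mathbb E[N(N-1)]\leq(p+1)^2\frac{X_{p-1}[n]}{X_{p+1}[n]}.
\]
From $\mathbb E[N]^2\leq\mathbb E[N^2]$ we get $X_p[n]^2\leq X_{p+1}[n]\big(X_{p-1}[n]+X_p[n]/(p+1)\big)$. So, for every $x>0$, we have the coefficientwise inequality
\[
2X_p\leq xX_{p+1}+x^{-1}\big(X_{p-1}+X_p/(p+1)\big).
\]
Take $p=j+k$, multiply by $F^1_j$, sum over $j\geq L$ and pass to the limit. This gives $2E^1_k\leq xE^1_{k+1}+x^{-1}E^1_{k-1}$, and it remains to optimise over $x$.
\end{proof}

The next lemma is a classical fact about killed random walks. The end of its proof is a lemma of Shanbhag \cite{Sha}.

\begin{lemm}\label{lem:growth}
If $\phi\geq0$ is finite, not identically zero, and satisfies $Q_\tau\phi=\phi$, then $\phi(p)\gtrsim\beta_\tau^p\sqrt p$.
\end{lemm}

\begin{proof}
Extend $\phi$ by $0$ to $p\leq0$, and set $\psi(p)=\phi(p)-\sum_k\chi_k\phi(p-k)$. Iterating $\phi=Q\phi$ until the path goes below $p$ shows that $\psi\geq0$. We have $\phi(p)=\sum_{j\geq1}r_{p-j}\psi(j)$. Substituting this in $\phi=Q\phi$ and using \eqref{eq:WH} gives
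\begin{equation}\label{eq:psi}
\psi(p)=\sum_{k\geq0}\eta_k\psi(p+k),\qquad p\geq1.
\end{equation}
Here $\eta_1>0$, and so $\eta_0<1$. A zero of $\psi$ would propagate first to the right and then to the left. Thus $\psi>0$.

Let $x=\sup_p\psi(p+1)/\psi(p)\leq1/\eta_1$. The function $\psi^*(p)=x\psi(p)-\psi(p+1)$ is a nonnegative solution of \eqref{eq:psi}, so $\psi^*(p+k)\leq\eta_1^{-k}\psi^*(p)$. Choose $p_i$ with $\psi^*(p_i)/\psi(p_i)\to0$. Then $\psi(p_i+k)/\psi(p_i)\to x^k$ for every $k$, and Fatou's lemma gives $\sum_k\eta_kx^k\leq1$. On the other hand, $\psi(p+k)\leq x^k\psi(p)$ for all $p$ and $k$. So \eqref{eq:psi} forces $\psi(p+1)=x\psi(p)$ and $\sum_k\eta_kx^k=1$. By Lemma~\ref{lem:ladder}, $x\geq\beta$. Finally $\phi(p)\gtrsim\sum_{j=1}^pr_{p-j}\beta^j\asymp\beta^p\sqrt p$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} when $\theta=1$]
\textbf{1 -- The defects and the functions $\phi_\tau$ vanish.}
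We first note that
\begin{equation}\label{eq:impossible}
\phi_\tau(p)\gtrsim\beta_\tau^p\sqrt p\quad\text{is impossible for }\tau\in\{0,1\}.
\end{equation}
Otherwise, by \eqref{eq:H} and $\theta=1$, the sum in \eqref{eq:riesz} for the type $1-\tau$ would dominate $\sum_j1/j$.

Suppose that some $E^1_k$ is positive. By Lemma~\ref{lem:logconvex} they all are, and $E^1_k\geq E_0^1x^k$ for all $k\in\mathbb Z$, where $x=E^1_1/E^1_0$. If $x\geq\beta_0$, then $e_0(p)\gtrsim\beta_0^p$. If $x<\beta_0$, then $e_1(p)\gtrsim\beta_0^{-dp}=\beta_1^p$. The paths from $p$ to $j\leq p$ that stay above $j$ before their end have total weight $r_{p-j}$, so $\phi_\tau(p)\geq\sum_{j=1}^pr_{p-j}e_\tau(j)$. Both cases therefore contradict \eqref{eq:impossible}. Hence $E_k^1=0$ for all $k$, and all the defects vanish by \eqref{eq:dom}.

Now $\phi_\tau=\lim_mQ_\tau^mu_\tau$ satisfies $Q_\tau\phi_\tau=\phi_\tau$, by dominated convergence. Lemma~\ref{lem:growth} and \eqref{eq:impossible} give $\phi_0=\phi_1=0$. Since $Q_a\leq Q_1$ and $u_a\leq u_1$, we also get $\phi_a=0$ for every $a$.

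\medskip\noindent\textbf{2 -- Reduction to one kernel.}
Set $f(p)=\dot X_{dp}\,\beta_0^{-dp}p^{-1/2}$. By \eqref{eq:riesz}, $f$ determines linearly all the $\dot F^a_{dp}$, and then all the $\dot X_p$. Applying \eqref{eq:riesz} twice gives $f=Kf$, where
\[
K(p,k)=\frac q4\,\beta_0^{d(k-p)}\sqrt{\frac kp}\,\sum_{a\in S}\sum_{j\geq1}H_0(dp,dj)H_a(j,k).
\]
This positive kernel does not depend on the good sequence. By \eqref{eq:H}, $H_a\leq H_1$ and $\theta=1$,
\begin{equation}\label{eq:K}
K(p,k)\asymp\sum_{j\geq1}\frac1{(p+j)(j+k)}\asymp\frac{1+\log(k/p)}k\qquad\text{for }p\leq k.
\end{equation}
It suffices to show that all positive solutions of $f=Kf$ are proportional.

\medskip\noindent\textbf{3 -- Harnack inequality.}
Let $f$ be a positive solution and let $N\geq1$. In this step the constants depend on neither $f$ nor $N$. Let $K_N$ be the restriction of $K$ to $\{1,\dots,N\}$. On this set,
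\[
f=K_Nf+b,\qquad b(p)=\sum_{k>N}K(p,k)f(k)>0.
\]
So $K_N$ has spectral radius less than $1$, and $f=G_Nb$ with $G_N=\sum_{m\geq0}K_N^m$.

Set $\Sigma=\sum_{k>N}(1+\log(k/N))f(k)/k$. For $p\leq N<k$, we have
\[
1+\log(k/N)\leq1+\log(k/p)\leq\big(1+\log(k/N)\big)\big(1+\log(N/p)\big).
\]
Hence $\Sigma\lesssim b(p)\lesssim\Sigma\,(1+\log(N/p))$ by \eqref{eq:K}. The same estimate gives $K_N\one(p)\gtrsim\sum_{k=p}^N1/k\geq\log(N/p)$, where $\one$ is the constant function. Thus
\[
\Sigma\,\one\lesssim b\lesssim\Sigma\,(\one+K_N\one).
\]
Since $G_NK_N\one\leq G_N\one$, we obtain $f\asymp\Sigma\,G_N\one$ on $\{1,\dots,N\}$. As $N$ is arbitrary, there is a constant $C$ such that any two positive solutions satisfy
\begin{equation}\label{eq:harnack}
\sup_p\frac{f(p)}{f^*(p)}\leq C\inf_p\frac{f(p)}{f^*(p)}.
\end{equation}

We finish in the way that is standard in potential theory. Let $c$ be the infimum in \eqref{eq:harnack}. Then $f-cf^*$ is a nonnegative solution, so it is either zero or positive everywhere. It cannot be positive, since \eqref{eq:harnack} would then apply to it and $\inf(f-cf^*)/f^*=0$. Hence $f=cf^*$.
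\end{proof}

\subsection{The case \texorpdfstring{$\theta<1$}{theta<1}: singular expansions}\label{sub:analytic}

Here we prove directly that the coefficients have asymptotic equivalents. We use three facts about analytic sets in a finite-dimensional complex manifold \cite[Chapter~1]{Chi}.
\begin{enumerate}
\item[(a)] The common zero set of any family of holomorphic functions is analytic. Near a given point, it is a finite union of pure-dimensional analytic sets whose germs at that point are irreducible.
\item[(b)] If a point of an analytic set is isolated in a level set of a holomorphic function on that set, then the dimension at this point is at most $1$.
\item[(c)] An irreducible germ of dimension $1$ is the homeomorphic image of a disc under a holomorphic map.
\end{enumerate}

\begin{proof}[Proof of \eqref{eq:goal} when $\theta<1$]
\textbf{1 -- A system of equations in a Banach space.}
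Choose $\lambda=(\lambda_\tau)$ with $\lambda_\tau>\beta_\tau$ for all $\tau$, and $\lambda_0^d\lambda_a<1$ for all $a\in S$. Consider vectors
\[
U=\big(t,\ (X_p)_{p\geq1},\ (F^a_{dp})_{a\in S,\,p\geq1},\ (\Delta_\tau)_\tau\big)
\]
with arbitrary complex coordinates. Each $\Delta_\tau$ is a polynomial of degree at most $2$ with constant term $1$, and accounts for two coordinates. Let $\cB_\lambda$ be the weighted $\ell^1$ space of such vectors in which $X_p$ has weight $\lambda_0^{-p}$ and $F^a_{dp}$ has weight $\lambda_a^{-p}$. Our generating series define a vector $U(t)$. This power series converges absolutely in $\cB_\lambda$ for $|t|\leq\rho$, because $\mu_\tau(-k)\leq\chi_k\lesssim\beta_\tau^k$ at $t=\rho$.

Let $\cW(R)$ be the Banach algebra of Laurent series $\sum c_kz^k$ with $\sum|c_k|R^k<\infty$. We write $[\,\cdot\,]_{>0}$ and $[\,\cdot\,]_{\leq0}$ for the projections on positive and nonpositive powers. By the choice of $\lambda$, formula \eqref{eq:mu} defines a continuous affine map $U\mapsto\hat\mu_\tau$ from $\cB_\lambda$ to $\cW(1/\lambda_\tau)$. Let $\cV$ be the set of $U\in\cB_\lambda$ such that no $\Delta_\tau$ vanishes on $\{|z|\leq1/\lambda_\tau\}$, equations \eqref{eq:X} and \eqref{eq:F} hold, and
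\begin{equation}\label{eq:cut}
\big[(1-\hat\mu_\tau)\Delta_\tau^{-1/2}\big]_{>0}=0\qquad\text{for every }\tau.
\end{equation}
All these equations are holomorphic in $U$.

Recall that $\chi(1/\beta_\tau)=1$ at $t=\rho$, and that the $\chi_k$ are nonconstant series in $t$ with nonnegative coefficients. Therefore, at the point $U(t)$,
\begin{equation}\label{eq:zeros}
\Delta_\tau\neq0\text{ on }\{|z|<1/\beta_\tau\}\text{ if }|t|\leq\rho,\qquad\Delta_\tau\neq0\text{ on }\{|z|\leq1/\beta_\tau\}\text{ if }|t|<\rho.
\end{equation}
Equation \eqref{eq:WH} reads $(1-\hat\mu_\tau)\Delta_\tau^{-1/2}=1-\eta$. So $U(t)\in\cV$ for $|t|\leq\rho$.

\medskip\noindent\textbf{2 -- Near each $U(t)$, the set $\cV$ is finite-dimensional.}
Equation \eqref{eq:cut} is equivalent to
\[
[\hat\mu_\tau]_{>0}=\Delta_\tau^{1/2}\Big[\big(1-[\hat\mu_\tau]_{\leq0}\big)\Delta_\tau^{-1/2}\Big]_{>0}.
\]
Each $X_p$ with $p\geq2$, and each $F^a_{dp}$, is a constant multiple of a coefficient of the left-hand side. Define $\Psi(U)$ by replacing these coordinates with the values given by the right-hand side, and keeping the finitely many others. Then $U=\Psi(U)$ on $\cV$.

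Suppose that $\lambda'_\tau\leq\lambda_\tau$ for all $\tau$, and that at $U(t)$ no $\Delta_\tau$ vanishes on $\{|z|\leq1/\lambda'_\tau\}$. Near $U(t)$, both $[\hat\mu_\tau]_{\leq0}$ and $\Delta_\tau^{\pm1/2}$ are holomorphic functions of $U\in\cB_\lambda$ with values in $\cW(1/\lambda_\tau')$. Hence $\Psi$ is holomorphic from a neighbourhood of $U(t)$ in $\cB_\lambda$ to the smaller space $\cB_{\lambda'}$.

If $|t|\leq\rho$, then by \eqref{eq:zeros} we can take $\beta_\tau<\lambda'_\tau<\lambda_\tau$. The inclusion of $\cB_{\lambda'}$ in $\cB_\lambda$ is then compact, so $\mathrm{Id}-D\Psi(U(t))$ is a Fredholm operator. Let $\pi$ be a projection on its range. By the implicit function theorem, the equation $\pi(U-\Psi(U))=0$ defines a finite-dimensional complex submanifold near $U(t)$. By (a), $\cV$ is locally an analytic subset of this manifold.

\medskip\noindent\textbf{3 -- For $|t|<\rho$, the set $\cV$ has dimension $1$ at $U(t)$.}
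By (b), it is enough to show that $U(t)$ is isolated among the points of $\cV$ with the same first coordinate. Suppose not. By Step 2, normalised secants accumulate at some $\xi\neq0$. This vector has first coordinate zero, and it is annihilated by the differentials of all the equations. In particular $\xi=D\Psi(U(t))\xi$. By \eqref{eq:zeros} and Step 2, $\xi\in\cB_{\lambda'}$ for some $\lambda'$ with $\lambda'_\tau<\beta_\tau$ for all $\tau$.

Write $\xi_A$ for the coordinate of $\xi$ indexed by the basic series $A$. By \eqref{eq:lower}, $|\xi_A|/\dot A$ tends to $0$ as the perimeter grows. So this ratio reaches its maximum $c$ at some $A$. Let $\mathcal L(t)$ be the Jacobian matrix, at $U(t)$, of the right-hand sides of \eqref{eq:X} and \eqref{eq:F} with respect to the basic series. Its entries are series in $t$ with nonnegative coefficients, and each row has a nonconstant entry. By \eqref{eq:harm}, $\sum_{A'}\mathcal L_{A,A'}(\rho)\dot A'\leq\dot A$. If $c>0$, we get
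\[
c\dot A=|\xi_A|=\Big|\sum_{A'}\mathcal L_{A,A'}(t)\,\xi_{A'}\Big|\leq c\sum_{A'}\mathcal L_{A,A'}(|t|)\,\dot A'<c\dot A,
\]
which is absurd. So all the $\xi_A$ vanish.

Let $\delta(z)$ be the component of $\xi$ along $\Delta_\tau$; it satisfies $\delta(0)=0$. Differentiating \eqref{eq:cut} gives $[(1-\eta)\,\delta/\Delta_\tau]_{>0}=0$. Since $|t|<\rho$, the series $\eta$ has norm less than $1$ in $\cW(1/\beta_\tau)$, and $\delta/\Delta_\tau$ belongs to this algebra by \eqref{eq:zeros}. Multiplying by $(1-\eta)^{-1}$, which has no positive power of $z$, shows that $\delta/\Delta_\tau$ has none either. Hence $\delta=0$. So $\xi=0$, a contradiction.

\medskip\noindent\textbf{4 -- Puiseux expansions.}
Fix $t_0$ with $|t_0|=\rho$, and decompose $\cV$ near $U(t_0)$ as in (a). For small $\varepsilon$, the connected open set $\Omega=\{|t|<\rho,\ |t-t_0|<\varepsilon\}$ is covered by the preimages of the components under $t\mapsto U(t)$. These are finitely many analytic subsets of $\Omega$, so one of them is $\Omega$ itself. The corresponding component has dimension $1$ by Step 3.

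Let $\zeta\mapsto\Gamma(\zeta)$ be a parametrisation of this component as in (c), with $\Gamma(0)=U(t_0)$. Its first coordinate is nonconstant, so after a change of variable it equals $t_0(1-\zeta^m)$ for some $m\geq1$. The function $\Gamma^{-1}(U(t))$ is continuous, and its $m$-th power is $1-t/t_0$. Therefore, for one determination of the root,
\[
U(t)=\Gamma\big((1-t/t_0)^{1/m}\big)\qquad\text{for $t\in\Omega$ close to $t_0$.}
\]

\medskip\noindent\textbf{5 -- Asymptotics of the coefficients.}
Let $Y(t)$ be the vector of basic series, with the norm of $\cB_\lambda$. By Step 4 and compactness, $Y$ extends analytically to a disc of radius larger than $\rho$, slit radially from finitely many points of modulus $\rho$. At each of these points it has a convergent Puiseux expansion. The radius of convergence is $\rho$, so some non-integer exponent occurs. Let $\gamma-1>0$ be the smallest one.

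The transfer theorem for finitely many singularities \cite[Theorem~VI.5]{FS} allows us to take coefficients term by term in these expansions, error terms included. Its proof by Cauchy's formula applies unchanged to Banach-valued functions. It gives, in norm,
\[
\rho^nn^\gamma\,Y[n]=\sum_iy_i\,\omega_i^n+o(1).
\]
Here the sum is finite, the $\omega_i$ are distinct numbers of modulus $1$, and the vectors $y_i$ are not all zero.

For a basic series $A$, the sequence $a_n=\rho^nn^\gamma A[n]$ is therefore bounded. By Lemma~\ref{lem:ratio}, $a_{n+1}/a_n\to1$, so $a_{n+1}-a_n\to0$. A sum $\sum_ib_i\omega_i^n$ tends to zero only if all the $b_i$ vanish, so only $\omega_i=1$ contributes. Thus $a_n$ converges for every $A$. The limit is nonzero for at least one $A$, and hence for all of them by Lemma~\ref{lem:ratio}. So all the ratios $A[n]/X_1[n]$ converge, and $Z_n\asymp\rho^{-n}n^{-\gamma}$.

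The estimate in norm also gives, uniformly in $n$ and $p$,
\[
X_p[n]\lesssim\lambda_0^p\,\rho^{-n}(n+1)^{-\gamma},\qquad F^a_{dp}[n]\lesssim\lambda_a^p\,\rho^{-n}(n+1)^{-\gamma}.
\]
Since $\gamma>1$, for fixed $k$ we get $(F^a_{dj}X_{dj+k})[n]\lesssim(\lambda_0^d\lambda_a)^jZ_n$. So the defects vanish. This proves \eqref{eq:goal}, and completes the proof of Theorem~\ref{th:enum}.
\end{proof}

\section{Local weak convergence}

\subsection{Degree of the root and tightness}

In this subsection $J$ is arbitrary. Let $D$ be the degree of the root vertex.

\begin{lemm}\label{lem:degree}
There are $c,C>0$ such that $\pn(D\geq k)\leq Ce^{-ck}$ for all $n$ and $k$.
\end{lemm}

\begin{proof}
Choose $k\geq1$ corners around the root vertex $x$, one of them being the root corner. There are $\binom{D-1}{k-1}$ choices. Blow $x$ up into a cycle of length $k$, with one edge in each chosen corner. The half-edges between two consecutive chosen corners stay attached to the same vertex of the cycle. Put a new vertex inside the cycle, and one in each face that contained a chosen corner, and join each of them to all the corners of its face. The new edges are closed and the new vertices take the spin of $x$. Root the result on the edge of the cycle that comes from the root corner, with the centre on its right.

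This operation is injective. The centre is the apex of the root face, and it determines the cycle. The other added vertices are the apexes of the triangles on the outer side of the cycle. Deleting all of them and contracting the cycle restores the triangulation and the chosen corners.

The numbers of vertices and of clusters each increase by an amount between $0$ and $2k$, and the open edges keep their weights. So the weight is multiplied by at least $c_0^k$, for some $c_0>0$. By Lemma~\ref{lem:ratio}, the ratios $Z_{m+1}/Z_m$ are bounded. Hence
\[
\en\binom{D-1}{k-1}\leq c_0^{-k}\sum_{m=0}^{2k}\frac{Z_{n+m}}{Z_n}\leq C_0^k
\]
for all $n$ and $k$. Multiplying by $\varepsilon^{k-1}$ with $\varepsilon=1/(2C_0)$ and summing over $k$ gives $\en[(1+\varepsilon)^{D-1}]\leq2C_0$.
\end{proof}

\begin{prop}\label{prop:tight}
The sequence $(\pn)$ is tight for the local topology.
\end{prop}

\begin{proof}
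We follow \cite[Lemma~4.4]{AS}. Under $\pn$ the root is a uniform oriented edge, so $\pn$ is invariant under re-rooting along a simple random walk. Consider the event that all vertices at distance less than $R$ from the root have degree at most $L$, while some vertex at distance $R$ has degree at least $L'$. On this event, the walk is at that vertex at time $R$ with probability at least $L^{-R}$. So the event has probability at most $L^R\,\pn(D\geq L')$. By Lemma~\ref{lem:degree} and induction on $R$, the largest degree in each ball is tight. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

One-endedness is part of Theorem~\ref{th:rec}, proved in the next section, so we only prove convergence here. View a map as a set of faces whose sides are glued in pairs. The \emph{dual ball} $B_R^*$ records the faces at dual distance at most $R$ from the root face, the gluings between them, the spins at their corners and the states of their sides. Dual balls are continuous for the local topology, and they determine a locally finite decorated triangulation. By Proposition~\ref{prop:tight}, it is enough to show that each $B_R^*$ converges in law under $\pn$.

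\medskip\noindent\textbf{1 -- Exploration of a free piece.}
Let $\mathbf T_n$ be a free piece of perimeter $1$ and size $n$, sampled proportionally to its weight. We explore it so that the unexplored part is always a single piece, free or wired, called the \emph{hole}. Initially the hole is $\mathbf T_n$ and only the root face is explored.

At each step, select a side along the contour of the hole, using only what has been explored, and move the root of the hole to that side. Apply the decomposition of Proposition~\ref{prop:tutte}, which produces two pieces. Reveal the smaller one, with any rule in case of a tie, and let the other be the new hole. Given the past, the hole is sampled proportionally to its weight among the pieces with a known type, perimeter and size.

Suppose that the hole is counted by the basic series $A$ and has size $n'=n-m$, with $m$ fixed. Fix a term $c_iA_i'A_i''$ in \eqref{eq:abstract}, and a piece $P$ counted by $A_i'$, of size $|P|$ and weight $w(P)$. For large $n$, the probability that the next step uses this term and reveals $P$ as its first piece is
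\[
c_i\,w(P)\,\frac{A_i''[n'-|P|]}{A[n']}\longrightarrow c_i\,w(P)\,\rho^{|P|}\,\frac{\kappa(A_i'')}{\kappa(A)},
\]
by Theorem~\ref{th:enum}. The same holds with $A_i'$ and $A_i''$ exchanged. By \eqref{eq:linear}, these limits sum to $1$. They therefore define an infinite exploration, and for every $k$ the first $k$ steps of the exploration of $\mathbf T_n$ converge to it in total variation.

\medskip\noindent\textbf{2 -- The exploration finds the dual balls.}
Keep the sides of explored faces that lie along the hole in a queue, oldest first, and always select the first one. If the hole is free, this side is glued to the triangle removed in that step. If the hole is wired, there are three possibilities. The side may be glued to another side of the queue, or to a triangle of a revealed free piece. Otherwise it lies along the new hole, which is then free, and it is glued at the next step.

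So the first side leaves the queue within two steps, and its partner is then known. Each step adds finitely many sides to the queue. Hence the limiting exploration determines $B_R^*$ after an almost surely finite number of steps. It follows that $B_R^*(\mathbf T_n)$ converges in law for every $R$.

\medskip\noindent\textbf{3 -- Back to the sphere.}
Take a decorated triangulation of the sphere with $n$ vertices. Inside its root face, draw a new vertex carrying a loop. Triangulate the annulus between the loop and the contour of the face with four closed edges, according to a fixed rule. Declare the inside of the loop to be the root face.

This is a weight-preserving bijection onto the set $\mathcal E$ of free pieces of perimeter $1$ and size $n$ whose boundary is surrounded by four triangles in the prescribed pattern. So $\pn$ is the image of the law of $\mathbf T_n$ conditioned on $\mathcal E$. The event $\mathcal E$ is determined by $B^*_4(\mathbf T_n)$. Its probability is $Z_n/X_1[n]$, which is bounded below by Lemma~\ref{lem:ratio}. On $\mathcal E$, the dual ball $B_R^*$ of the original triangulation is a function of $B^*_{R+4}(\mathbf T_n)$. By Step 2, $B_R^*$ converges in law under $\pn$.\qed

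\section{The limits are almost surely one-ended and recurrent}

\begin{proof}[Proof of Theorem~\ref{th:rec}]
Let $J$ be arbitrary. Tightness is Proposition~\ref{prop:tight}. Consider a subsequential limit; it is almost surely infinite.

Suppose that it has several ends with positive probability. We argue as in \cite[Lemma~3.3 and Corollary~3.4]{AS}. On that event, the boundary of some ball contains a simple cycle with infinitely many vertices on each side. By re-rooting along the random walk, there are $k\geq1$ and $\varepsilon>0$ with the following property. For every $N$ and infinitely many $n$, with $\pn$-probability at least $\varepsilon$, the root edge lies on a simple cycle of length $k$ with at least $N$ vertices on each side.

Cut along this cycle, and fill each of the two holes with a vertex joined to its corners by closed edges. We obtain, injectively, two rooted triangulations with $n+k+2$ vertices in total. The weight changes by a factor bounded in terms of $k$. Hence
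\[
\varepsilon\leq\frac{C_k}{Z_n}\sum_{\substack{n_1+n_2=n+k+2\\ n_1,n_2\geq N}}Z_{n_1}Z_{n_2}.
\]
For large $N$ this contradicts Lemmas~\ref{lem:ratio} and~\ref{lem:conv}. So the limit is almost surely one-ended.

Finally, \cite[Theorem~1.1]{GGN} states that a distributional local limit of finite planar graphs, rooted at a vertex chosen proportionally to its degree, is almost surely recurrent if the degree of its root has an exponential tail. Loops and multiple edges do not matter here, since each edge can be subdivided into three. Lemma~\ref{lem:degree} provides the tail bound, and the theorem follows.
\end{proof}

\end{document}
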